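\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Spherical diffraction and Moser's problem]{Spherical diffraction and\\ the lattice point problem of Moser}
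\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent in the lattice point problem of L.~Moser for convex bodies. In every dimension $d\geq2$, a convex body of large volume $V$ can be moved rigidly so as to contain at least $V+V^{(d-1)/(2d)-\epsilon}$ integer points, and the exponent $(d-1)/(2d)$ cannot be increased. In the plane this replaces Beck's exponent $1/9$ by the sharp exponent $1/4$. For the upper bound we construct a $C^2$ body of positive curvature whose dilates by $R$ have discrepancy $O(R^{(d-1)/2}(\log R)^c)$, in every position and with respect to every lattice. For $d=2$ this is the exponent conjectured for the disc in the Gauss circle problem. Both proofs work with the Fourier expansion of the discrepancy, and the second one extends to smoothly weighted arithmetic model sets.
\end{abstract}

\maketitle

\section{Introduction}

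A set of volume $V$ in $\R^d$ contains $V$ integer points on average over its translates. L.~Moser asked whether one can always exceed this number by an amount which tends to infinity with $V$, if rotations are allowed as well; see \cite{Beck}. This article determines the size of the gain for convex bodies, up to a factor $V^{o(1)}$, in every dimension $d\geq2$.

Let $G=O(d)\ltimes\R^d$ be the Euclidean motion group and let $L<\R^d$ be a lattice of covolume one. We consider the quantities
\[
M_L^\pm(V):=\inf_C\ \sup_{g\in G}\ \pm\big(\#(gC\cap L)-V\big),
\]
where $C$ runs through all convex bodies of volume $V$. In the classical case $L=\Z^2$, Beck \cite{Beck} answered Moser's question for convex regions by establishing the lower bound $V^{1/9}$. Upper bounds come from bodies whose discrepancy is small in all positions. Huxley's estimate \cite{Huxley}, applied to discs, gives $O(V^{131/416+\epsilon})$; for centred discs the exponent was lowered slightly by Li and Yang \cite{LY}. The exponent $1/4$ would follow from a version of Hardy's conjecture on the circle problem which is uniform in the centre. We are not aware of better bounds on either side. Our first result closes the gap between the exponents.

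\begin{theorem}[Moser's problem for convex bodies]\label{Moser}
Let $d\geq2$. There is a constant $c=c(d)$ such that for every lattice $L<\R^d$ of covolume one, every $\epsilon>0$ and all sufficiently large $V$,
\[
V^{\frac{d-1}{2d}-\epsilon}\ \leq\ M_L^\pm(V)\ \leq\ V^{\frac{d-1}{2d}}(\log V)^c.
\]
\end{theorem}

The upper bound is unconditional, and it is attained by the dilates of a single body.

\begin{theorem}[Square root cancellation in every position]\label{Body}
For every $d\geq2$ there exist $c>0$ and a convex body $B\subset\R^d$, with $C^2$ boundary of positive Gaussian curvature, such that for every lattice $L<\R^d$ and all $R\geq2$,
\[
\sup_{g\in G}\left|\#\big(g(RB)\cap L\big)-\frac{\vol(RB)}{\covol(L)}\right|\ \ll_L\ R^{\frac{d-1}{2}}(\log R)^c.
\]
The body can be chosen arbitrarily $C^2$-close to the unit ball.
\end{theorem}

To our knowledge, no positively curved body was previously known to have discrepancy $O(R^{(d-1)/2+\epsilon})$, in any dimension $d\geq2$ and even in one fixed position. The general bounds for smooth bodies, which go back to Hlawka \cite{Hlawka}, have exponents larger than $d-2$; see \cite{Guo}. For $d\geq5$ the discrepancy of the ball has exact order $R^{d-2}$, so that the ball does not satisfy Theorem~\ref{Body}. For $d\geq4$ and almost all axis-parallel ellipsoids, Jarn\'ik obtained the exponent $d/2+\epsilon$. We refer to the survey \cite{IKKN} for these results. Polytopes can have much smaller discrepancy for suitable orientations \cite{Skriganov}, but by Theorem~\ref{Moser} this cannot persist under all rotations. Our results say nothing about the circle problem itself, about bodies smoother than $C^2$ in Theorem~\ref{Body}, or about Moser's question for non-convex sets.

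Our setting is related to the approach of Bj\"orklund, Hartnick and Pogorzelski \cite{BHP3} to spherical diffraction. They regard a sum over a model set as a periodization on a homogeneous space, and decompose it over the spherical spectrum, with coefficients given by a transform of the window. For the Gelfand pair $(G,O(d))$ and a lattice $L$, the non-trivial part of this spectrum consists of the \emph{Bragg spheres} $\{\eta\in\R^d:|\eta|=|\xi|\}$, where $\xi\neq0$ lies in the dual lattice $L^\perp$. The corresponding Parseval identity reads
\begin{equation}\label{Parseval}
\int_{O(d)}\int_{\R^d/L}\big|\#\big(C\cap k(L+y)\big)-V\big|^2\,dy\,dk=\sum_{\xi\in L^\perp\setminus\{0\}}\int_{O(d)}|\widehat{\one}_C(k\xi)|^2\,dk.
\end{equation}
In this special case the formula is classical; compare Kendall \cite{Kendall} and the powder diffraction of \cite{BFG}. The same spheres govern the Steinhaus tiling problem \cite{KW,KP}. For dilates of a smooth positively curved body the right-hand side of \eqref{Parseval} is $O(R^{d-1})$, which suggests the exponent in both theorems. Two difficulties remain.

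For the lower bound, we have to rule out that $\widehat{\one}_C$ is small on all Bragg spheres. For balls this issue was studied by Parnovski and Sobolev \cite{PS}, who exploited the non-linear distribution of the radii of these spheres. For a general convex body we build on each Bragg sphere a narrow beam, as in Knapp's example from restriction theory, and send it through a flat piece of $\partial C$. When these beams are averaged over many spheres, they remain in phase where they enter $C$ and cancel where they leave.

For the upper bound, we have to pass from a mean square to a supremum. We perturb the sphere randomly at all scales, almost as strongly as convexity permits. For a fixed position, a smoothed discrepancy then becomes a martingale in the scale. Its quadratic variation does not involve the phases of the Bragg peaks. It is controlled by a count of pairs of peaks with nearly the same direction, and this count gives $R^{d-1}$ up to logarithms. The combination of independent perturbations with a large deviation bound and a finite net is familiar from discrepancy theory \cite{BC}, where one perturbs the points rather than the body. Lattice points near random curves were studied, with a different aim, by Sinai \cite{Sinai} and Major \cite{Major}.

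Since only the diffraction enters this argument, it also applies to aperiodic point sets. The weighted model sets $\omega_{A,y}$ in the following statement are introduced in Definition~\ref{DefModel}; they include the Dirac combs of all translated lattices.

\begin{theorem}[Square root cancellation for weighted model sets]\label{Model}
Fix $d\geq2$, a totally real number field and a smooth window $w$. There exist $c>0$ and a convex body $B$, with $C^2$ boundary of positive Gaussian curvature and arbitrarily $C^2$-close to the unit ball, such that for every compact $\mathcal A\subset\mathrm{GL}_d(\R)$ and all $R\geq2$,
\[
\sup_{A\in\mathcal A}\ \sup_y\ \big|\omega_{A,y}(RB)-\dens(A)\vol(RB)\big|\ \ll_{\mathcal A}\ R^{\frac{d-1}{2}}(\log R)^c.
\]
\end{theorem}

In Section~\ref{SecPrelim} we set up the diffraction of weighted model sets. Section~\ref{SecLower} contains the proof of the lower bound in Theorem~\ref{Moser}. In Section~\ref{SecUpper} we prove Theorem~\ref{Model}, and deduce Theorem~\ref{Body} and the upper bound in Theorem~\ref{Moser}. The count of nearly parallel Bragg peaks is carried out in Appendix~\ref{AppPairs}.

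\section{Preliminaries on spherical diffraction}\label{SecPrelim}

\subsection{Notational conventions}

The dimension $d\geq2$ is fixed throughout.

\begin{remark}[Notations concerning Fourier transforms]
We write $e(s):=e^{2\pi is}$ and $\widehat f(\xi):=\int f(x)e(-\langle\xi,x\rangle)\,dx$. For a measure $\mu$ we abbreviate $\mu(f):=\int f\,d\mu$.
\end{remark}

\begin{remark}[Notations concerning constants]
The expressions $X\ll Y$ and $X=O(Y)$ have the same meaning, and $X\asymp Y$ stands for $X\ll Y\ll X$. Implied constants may depend on $d$, on the data fixed at the beginning of a section, and on the order of any derivative or decay estimate under consideration. A \emph{dyadic} number is an integer power of $2$.
\end{remark}

\subsection{Weighted model sets and their Bragg peaks}

Let $\F\subset\R$ be a totally real number field of degree $m+1$, with ring of integers $\cO$ and with non-identical embeddings $\sigma_1,\dots,\sigma_m$. For $\gamma\in\F^d$ we set $\gamma^*:=(\sigma_1\gamma,\dots,\sigma_m\gamma)$. Then
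\[
\Gamma:=\{(\gamma,\gamma^*):\gamma\in\cO^d\}
\]
is a lattice in $\R^d\times\R^{dm}$. A \emph{smooth window} is a non-negative function $w\in C_c^\infty(\R^{dm})$. We allow $\F=\Q$, in which case we take $w=1$.

\begin{definition}\label{DefModel}
For $A\in\mathrm{GL}_d(\R)$ and $y=(y_1,y_2)\in\R^d\times\R^{dm}$, the associated \emph{weighted model set} and its \emph{density} are
\[
\omega_{A,y}:=\sum_{\gamma\in\cO^d}w(\gamma^*+y_2)\,\delta_{A(\gamma+y_1)}\quad\text{and}\quad\dens(A):=\frac{\widehat w(0)}{|\det A|\covol(\Gamma)}.
\]
We denote by $\mu_{A,y}$ the signed measure $\omega_{A,y}-\dens(A)\,dx$.
\end{definition}

These measures depend on $y$ only modulo $\Gamma$. The dual lattice $\Gamma^\perp$ is obtained from the inverse different of $\F$ in the same way as $\Gamma$ is obtained from $\cO$. In particular it is contained in $q^{-1}\Gamma$ for some integer $q\geq1$. We define the set of non-trivial \emph{Bragg peaks} by
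\[
\Xi_A:=\{A^{-\top}\zeta:(\zeta,\zeta^*)\in\Gamma^\perp,\ \zeta\neq0\},
\]
and for $\xi=A^{-\top}\zeta\in\Xi_A$ we write $\xi^*:=\zeta^*$. All estimates in the remainder of this section are uniform in $y$ and in $A\in\mathcal A$, where $\mathcal A\subset\mathrm{GL}_d(\R)$ is a fixed compact set.

\begin{proposition}[Diffraction bound]\label{Diffraction}
The total variation of $\mu_{A,y}$ on any ball of radius one is $O(1)$. For every $N$ and every $f\in C_c^\infty(\R^d)$ we have
\begin{equation}\label{Poisson}
|\mu_{A,y}(f)|\ll\sum_{\xi\in\Xi_A}(1+|\xi^*|)^{-N}\,|\widehat f(\xi)|.
\end{equation}
Moreover,
\begin{equation}\label{Repulsion}
|\xi|\gg(1+|\xi^*|)^{-m}\qquad(\xi\in\Xi_A).
\end{equation}
\end{proposition}

\begin{proof}
A non-zero element of $\cO$ has norm at least one in absolute value. This gives \eqref{Repulsion}. Applied to differences, it shows that the support of $\omega_{A,y}$ is uniformly discrete, which gives the first claim. Poisson summation on $\Gamma$ yields Meyer's formula \cite{Meyer}
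\[
\omega_{A,y}(f)=\frac{1}{|\det A|\covol(\Gamma)}\sum_{(\zeta,\zeta^*)\in\Gamma^\perp}\widehat w(\zeta^*)\,\widehat f(A^{-\top}\zeta)\,e\big(\langle(\zeta,\zeta^*),y\rangle\big).
\]
The term $\zeta=0$ equals $\dens(A)\int f$, and $\widehat w$ decays rapidly. This proves \eqref{Poisson}.
\end{proof}

Averaging the squared coefficients in this formula over $O(d)$ gives the spherical diffraction for the motion group, as in \cite[Sec.~4.4]{BHP3}. We will need one piece of information which is lost in this average, namely that the peaks do not cluster in few directions.

\begin{proposition}[Nearly parallel Bragg peaks]\label{Pairs}
There is $c_0=c_0(d,m)$ such that for all $Y\geq1$ and $U,W>0$, the number of pairs $\xi,\xi'\in\Xi_A$ with
\[
|\xi^*|,|\xi'^*|\leq Y,\qquad|\xi|,|\xi'|\leq U\qquad\text{and}\qquad|\xi\wedge\xi'|\leq W
\]
is $O\big(Y^{c_0}(U^d\log(2+U)+U^2W^{d-1})\big)$.
\end{proposition}

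The proof is given in Appendix~\ref{AppPairs}.

\section{Lower bounds from the Bragg spheres}\label{SecLower}

\subsection{General setting}

In this section we fix a lattice $L$ of covolume one, linearly independent vectors $v_1,v_2\in L^\perp$ and a number $\epsilon>0$. For a convex body $C$ of volume $V$ we set
\[
\mathfrak M(C):=\sup\big\{|\widehat{\one}_C(\eta)|:|\eta|=|\xi|\text{ for some }\xi\in L^\perp\setminus\{0\}\big\}.
\]
This quantity does not change if $C$ is moved by an isometry. We are going to prove:

\begin{theorem}[Size on the Bragg spheres]\label{BraggLower}
If $V$ is sufficiently large, then every convex body $C$ of volume $V$ satisfies $\mathfrak M(C)\geq V^{\frac{d-1}{2d}-\epsilon}$.
\end{theorem}

This implies the lower bound in Theorem~\ref{Moser}, because a single Fourier coefficient forces deviations of both signs:

\begin{lemma}\label{OneSided}
For either choice of sign, $\sup_{g\in G}\pm(\#(gC\cap L)-V)\geq\mathfrak M(C)$.
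\end{lemma}

\begin{proof}
Let $k\in SO(d)$ and $\xi\in L^\perp\setminus\{0\}$. The real function $D(y):=\#(C\cap k(L+y))-V$ on $\R^d/L$ has mean zero, and its Fourier coefficient at $\xi$ is $\widehat{\one}_C(k\xi)$. For a suitable $\vartheta\in\R$ we thus have
\[
\int_{\R^d/L}D(y)\big(1\pm\cos(2\pi\langle\xi,y\rangle+\vartheta)\big)\,dy=\pm|\widehat{\one}_C(k\xi)|.
\]
Both weights are probability densities, and the claim follows.
\end{proof}

\subsection{A flat piece of the boundary}

We write points of $\R^d$ as $(y,t)\in\R^{d-1}\times\R$. We use John's theorem in the following form \cite{Ball}. The ellipsoid $E$ of maximal volume in $C$ contains $C$ after dilation by $d$ about its centre. If $E$ is the unit ball, then there are points $u_i\in\partial E\cap\partial C$ and weights $c_i>0$ with $\sum c_i\,u_i\otimes u_i=\mathrm{Id}$.

\begin{lemma}\label{Flat}
Assume that all widths of $C$ are at least $1/(10|v_1|)$. After moving $C$ by an isometry, there exist $h>0$ and a positive definite matrix $Q$ of size $d-1$ such that
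\begin{equation}\label{FlatSizes}
1\ll h\ll V^{1/d},\qquad\det Q\asymp V/h,\qquad\|Q^{-1}\|\ll1/h
\end{equation}
and
\begin{equation}\label{FlatShape}
\Big\{(y,t):4dh\,|Q^{-1}y|^2\leq t\leq\frac h{4d}\Big\}\ \subset\ C\ \subset\ \{(y,t):0\leq t\leq(d+1)h\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r_1\geq\dots\geq r_d$ be the semi-axes of $E$. Then $\vol(E)\asymp V$ and $1\ll r_d\ll V^{1/d}$. Apply John's identity after rescaling these axes to length one. Since $\sum c_i=d$, some contact point $u$ has last coordinate of absolute value at least $d^{-1/2}$. Before rescaling, the tangent plane at this point has distance
\[
h=|\mathrm{diag}(r_1,\dots,r_d)^{-1}u|^{-1}\in[r_d,\sqrt d\,r_d]
\]
from the centre of $E$, and it supports $C$. Choose orthonormal coordinates in which the contact point is the origin, the tangent plane is $\{t=0\}$ and the centre is $(y_0,h)$. The second inclusion in \eqref{FlatShape} then holds, and
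\[
E=\big\{(y,t):|Q^{-1}(y-(t/h)y_0)|^2+(1-t/h)^2\leq1\big\}
\]
for a positive definite $Q$ with $h\det Q\asymp V$. Since $E$ contains the ball of radius $r_d$ about its centre, we have $\|Q^{-1}\|\leq1/r_d$. For the same reason $(y_0,h-r_d)\in E$, which gives $|Q^{-1}y_0|\leq h/r_d\leq\sqrt d$.

Now let $(y,t)$ belong to the set on the left of \eqref{FlatShape}, and put $s:=t/h$. Then
\[
|Q^{-1}(y-sy_0)|\leq\sqrt{s/(4d)}+s\sqrt d\leq\sqrt s.
\]
As $s+(1-s)^2\leq1$, the point lies in $E\subset C$.
\end{proof}

\subsection{Cancellation between Bragg spheres}

For positive integers $n$ and $j$, the number $\rho_j:=|jv_1+nv_2|$ is the radius of a Bragg sphere.

\begin{lemma}\label{ExpSum}
For every $a\geq1$ there exist an integer $J\geq1$ and $\kappa>0$ such that for all $n\geq2$, all intervals $I\subset(Jn,2Jn]$ and all $t\in[n^{-1/2},n^a]$,
\[
\Big|\sum_{j\in I\cap\Z}e(t\rho_j)\Big|\ll_a n^{1-\kappa}.
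\]
\end{lemma}

\begin{proof}
We use van der Corput's estimate \cite[Thms.~5.9 and 5.13]{Titchmarsh}: if $k\geq2$ and a real function $f$ satisfies $|f^{(k)}|\asymp\lambda$ on an interval $I$ of length $O(n)$, then
\begin{equation}\label{vdC}
\sum_{j\in I\cap\Z}e(f(j))\ll n\lambda^{1/(2^k-2)}+n^{1-2^{2-k}}\lambda^{-1/(2^k-2)}.
\end{equation}
We have $\rho_j=n\,p(j/n)$, where $p(s):=|sv_1+v_2|$. For large $s$ there is a convergent expansion $p(s)=p_1s+p_0+p_{-1}s^{-1}+\cdots$, in which $p_{-1}=|v_1\wedge v_2|^2/(2|v_1|^3)\neq0$. Hence we can choose $J$ such that $p^{(k)}$ has no zero on $[J,2J]$ for $2\leq k\leq a+3$.

Given $t$, there is a $k$ in this range with $\lambda:=tn^{1-k}\in[n^{-3/2},n^{-1/2}]$. Then \eqref{vdC} applies to $f(j)=t\rho_j$. Both of its terms save a power of $n$, since $2^{2-k}>\frac32(2^k-2)^{-1}$ for $k\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BraggLower}]
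If $C$ has width less than $1/(10|v_1|)$ in the direction of a unit vector $u$, then $|\widehat{\one}_C(|v_1|u)|\geq V/2$ and we are done. We may thus assume that $C$ is as in Lemma~\ref{Flat}.

Set $n:=\lceil V^{\epsilon/d}\rceil$, and take $J$ and $\kappa$ from Lemma~\ref{ExpSum} with $a:=1+1/\epsilon$. For large $V$ we have $(d+1)h\leq n^a$. Let $\Lambda$ be a large constant, to be chosen below. We indicate the dependence of implied constants on $\Lambda$, and we assume that $V$ is large in terms of $\Lambda$. Fix a Schwartz function $b$ on $\R^{d-1}$ such that $\int b=1$ and $\widehat b$ is supported in the unit ball. Put
\[
P:=\frac{Q}{\Lambda\sqrt{hn}}\qquad\text{and}\qquad z:=P^{-1}y.
\]
By \eqref{FlatSizes} we have $\|P^{-1}\|^2\ll\Lambda^2n/h\ll\Lambda^2n$. For $\rho\asymp n$ we can therefore define a beam
\[
u_\rho(y,t):=\int\widehat b(\zeta)\,e\Big(\langle P^{-1}\zeta,y\rangle+t\sqrt{\rho^2-|P^{-1}\zeta|^2}\Big)\,d\zeta.
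\]
All plane waves in this integral have frequencies of length $\rho$. Hence the average
\[
\mathcal U:=\frac1{Jn}\sum_{Jn<j\leq2Jn}u_{\rho_j}
\]
satisfies $|\int_C\partial_t\,\mathcal U|\ll n\,\mathfrak M(C)$. Let $C'$ be the projection of $C$ to $\R^{d-1}$, and let $[t_-(y),t_+(y)]$ be the fibre of $C$ over $y\in C'$. Integrating in $t$ we obtain
\begin{equation}\label{InOut}
\Big|\int_{C'}\big(\mathcal U(y,t_-(y))-\mathcal U(y,t_+(y))\big)\,dy\Big|\ll n\,\mathfrak M(C).
\end{equation}

To evaluate the left-hand side we write $u_\rho(y,t)=e(t\rho)\,b_{t,\rho}(z)$, where
\[
b_{t,\rho}(z):=\int\widehat b(\zeta)\,e(t\theta(\zeta,\rho))\,e(\langle\zeta,z\rangle)\,d\zeta,\qquad\theta(\zeta,\rho):=\sqrt{\rho^2-|P^{-1}\zeta|^2}-\rho.
\]
For $|\zeta|\leq1$, the functions $\theta$ and $n\,\partial_\rho\theta$ are $O(\Lambda^2/h)$, and so are all their $\zeta$-derivatives. Integrating by parts $d$ times in $\zeta$ we find
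\begin{align}
|\mathcal U(y,t)-b(z)|&\ll nt\,(1+|z|)^{-d}&&(0\leq t\leq n^{-1}),\label{Beam1}\\
|\mathcal U(y,t)|&\ll(1+|z|)^{-d}&&(0\leq t\leq n^{-1/2}).\label{Beam2}
\end{align}
In the same way, $|b_{t,\rho}(z)|+n|\partial_\rho b_{t,\rho}(z)|\ll_\Lambda(1+|z|)^{-d}$ for $0\leq t\leq(d+1)h$. Summation by parts and Lemma~\ref{ExpSum} thus give
\begin{equation}\label{Beam3}
|\mathcal U(y,t)|\ll_\Lambda n^{-\kappa}(1+|z|)^{-d}\qquad(n^{-1/2}\leq t\leq(d+1)h).
\end{equation}

If $|z|\leq\Lambda^{1/2}$, then \eqref{FlatShape} shows that $y\in C'$, that $0\leq t_-(y)\leq4d/(\Lambda n)$ and that $t_+(y)\geq h/(4d)\geq n^{-1/2}$. For these $y$ we apply \eqref{Beam1} at $t_-(y)$ and \eqref{Beam3} at $t_+(y)$. For all other $y\in C'$ we bound both terms by \eqref{Beam2} or \eqref{Beam3}. Since $z$ ranges over $\R^{d-1}$, the integral in \eqref{InOut} equals
\[
\det P\cdot\big(1+O(\Lambda^{-1/2})+O_\Lambda(n^{-\kappa})\big).
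\]
We now fix $\Lambda$ so large that the first error term is at most $1/4$. For large $V$ we conclude from \eqref{InOut} and \eqref{FlatSizes} that
\[
\mathfrak M(C)\gg\frac{\det P}{n}\gg V\,(hn)^{-\frac{d+1}2}\gg V^{\frac{d-1}{2d}-\frac{3\epsilon}4}.
\]
This proves the theorem.
\end{proof}

\section{Upper bounds for random convex bodies}\label{SecUpper}

\subsection{General setting}

In this section we fix a field $\F$ and a window $w$ as in Section~\ref{SecPrelim}. Functions on the sphere $S^{d-1}$ are extended to $\R^d\setminus\{0\}$ so as to be constant on rays.

For every $k\geq1$ we choose a maximal $2^{-k}$-separated set $\{u_{k,j}\}_j$ in $S^{d-1}$. It has $O(2^{k(d-1)})$ elements. By normalizing bump functions we obtain smooth functions $\phi_{k,j}\geq0$ on $S^{d-1}$, supported within distance $2^{1-k}$ of $u_{k,j}$, such that
\begin{equation}\label{Partition}
\sum_j\phi_{k,j}^2=1\qquad\text{and}\qquad\|\phi_{k,j}\|_{C^n}\ll2^{nk}\quad(n\geq0).
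\end{equation}
For fixed $k$ their supports have bounded overlap. Let $\beta_{k,j}$ be independent standard Brownian motions on $[0,1]$, put $a_k:=k^{-3}4^{-k}$, and let $k_0$ be a large integer. For a time $\tau=k+s$, where $k\geq k_0$ is an integer and $0\leq s<1$, we define
\begin{align*}
r_\tau&:=1+\sum_{k_0\leq l<k}a_l\sum_j\beta_{l,j}(1)\,\phi_{l,j}+a_k\sum_j\beta_{k,j}(s)\,\phi_{k,j},\\
v_\tau&:=\Big((1-s)a_k^2+\sum_{l>k}a_l^2\Big)^{1/2}.
\end{align*}
Thus $a_k\ll v_\tau\leq2a_k$. Let $\tau_*$ be the first time $k+s$ at which $|\beta_{k,j}(s)|=k$ for some $j$, where we now allow $s=1$. By the reflection principle,
\[
\mathbb P(\tau_*<\infty)\ll\sum_{k\geq k_0}2^{k(d-1)}e^{-k^2/2}.
\]
For $\tau=k+s\leq\tau_*$ we deduce from \eqref{Partition} that
\begin{equation}\label{Norms}
\|r_\tau-1\|_{C^2}\ll1/k_0\qquad\text{and}\qquad\|r_\tau\|_{C^n}\ll2^{(n-2)k}\quad(n\geq2).
\end{equation}

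\begin{remark}[Construction of the body]\label{Construction}
If $k_0$ is large, then the event $\{\tau_*=\infty\}$ has probability at least $1/2$. On this event $r_\tau$ converges in $C^2$ to a function $r$, with $\|r-1\|_{C^2}\ll1/k_0$ and $\|r-r_k\|_\infty\ll4^{-k}$. For large $k_0$,
\[
B:=\{su:u\in S^{d-1},\ 0\leq s\leq r(u)\}
\]
is therefore a convex body with $C^2$ boundary of positive curvature, as close to the unit ball as we wish.

For $\tau\leq\tau_*$, the outer normal of the hypersurface $\{r_\tau(u)u\}$ is the normalization of $u-\nabla r_\tau(u)/r_\tau(u)$. It differs from $u$ by a map with Lipschitz constant $O(1/k_0)$. We fix $k_0$ so large that, in addition, $3/4\leq r_\tau\leq5/4$ and the normals at any two points $u,u'$ have distance at least $|u-u'|/2$.
\end{remark}

\subsection{The discrepancy martingale}

Until the end of Subsection~\ref{SubsecQV} we fix a compact set $\mathcal A\subset\mathrm{GL}_d(\R)$, a measure $\mu=\mu_{A,y}$ with $A\in\mathcal A$, and a large real number $R$. Implied constants may depend on $\mathcal A$, but not on $A$, $y$, $R$ or the Brownian motions. We set
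\[
k_1:=\lceil\tfrac14\log_2R\rceil\qquad\text{and}\qquad k_2:=\lceil2d\log_2R\rceil.
\]
Choose smooth functions $\chi_0,\chi_1:[0,\infty)\to[0,1]$, supported in $[0,1/2]$ and $[1/4,3]$ respectively, with $\chi_0+\chi_1=1$ on $[0,2]$. Let $\Phi$ be the standard normal distribution function. We approximate the indicator function of $RB$ by
\[
f_\tau(x):=\chi_0\Big(\frac{|x|}R\Big)+\chi_1\Big(\frac{|x|}R\Big)\,\Phi\Big(\frac{\psi_\tau(x/R)}{v_\tau}\Big),\qquad\text{where }\psi_\tau(p):=r_\tau(p)-|p|.
\]
Note that $f_\tau\in C_c^\infty(\R^d)$ and $0\leq f_\tau\leq1$.

For $k<\tau<k+1$, the number $\mu(f_\tau)$ is a smooth function of $\tau$ and of the finitely many variables $\beta_{k,j}(\tau-k)$. By \eqref{Partition}, the quadratic variation of $r_\tau(p)$ grows at the rate $a_k^2=-\frac{d}{d\tau}v_\tau^2$ at every point $p$. The drift in It\^o's formula therefore vanishes. Thus $\mu(f_\tau)$ is a continuous martingale, and
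\begin{equation}\label{Ito}
d\mu(f_\tau)=\sum_j\mu(\Theta_{\tau,j})\,d\beta_{k,j},
\end{equation}
where
\[
\Theta_{\tau,j}(x):=\frac{a_k}{v_\tau}\,\chi_1\Big(\frac{|x|}R\Big)\,\phi_{k,j}(x)\,\Phi'\Big(\frac{\psi_\tau(x/R)}{v_\tau}\Big).
\]

\begin{lemma}[Initial value]\label{Initial}
If $k_1\leq\tau_*$, then $\mu(f_{k_1})=O(1)$.
\end{lemma}

\begin{proof}
We have $2^{k_1}\asymp R^{1/4}$ and $v_{k_1}\gg R^{-1/2}(\log R)^{-3}$. By \eqref{Norms}, the derivatives of order $n\geq1$ of $x\mapsto\psi_{k_1}(x/R)/v_{k_1}$ are $O(R^{-n/3})$ for $|x|\asymp R$. The same then holds for $f_{k_1}$, whence
\[
|\widehat f_{k_1}(\xi)|\ll R^d(R^{1/3}|\xi|)^{-3d}=|\xi|^{-3d}.
\]
By \eqref{Repulsion} this is $O((1+|\xi^*|)^{3dm}(1+|\xi|)^{-3d})$ for $\xi\in\Xi_A$. The claim follows from \eqref{Poisson} with large $N$.
\end{proof}

\subsection{The quadratic variation}\label{SubsecQV}

The following deterministic estimate is the main step towards Theorem~\ref{Model}.

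\begin{proposition}[Bound for the quadratic variation]\label{QV}
There is $c_1=c_1(d,m)$ such that for $k_1\leq\tau\leq\min(k_2,\tau_*)$,
\[
\sum_j\mu(\Theta_{\tau,j})^2\ll R^{d-1}(\log R)^{c_1}.
\]
\end{proposition}

We fix such a time $\tau=k+s$ and drop it from the notation for $\psi$, $v$ and $\Theta_j$. We put
\[
\delta:=2^{-k},\qquad\ell:=R\delta,\qquad H:=\frac1{R\delta^2},
\]
so that $\ell^2H=R$ and $\ell\delta H=1$. Let $p_j:=r_\tau(u_{k,j})u_{k,j}$, and let $n_j$ be the outer unit normal of $\{\psi=0\}$ at $p_j$. By Remark~\ref{Construction} the vectors $n_j$ are $\delta/2$-separated. We write $\pi_j$ for the orthogonal projection onto $n_j^\perp$. The next lemma says that $\Theta_j$ behaves like a bump function on a plate of diameter $\ell$ and thickness $1/H$.

\begin{lemma}\label{Plate}
For every integer $N\geq0$ we have
\[
|\widehat\Theta_j(\xi)|\ll k^{3N}\,\frac{\ell^{d-1}}H\,\Big(1+\ell|\pi_j\xi|+\frac{|\xi|}H\Big)^{-N}.
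\]
\end{lemma}

\begin{proof}
For $z=(z',z_d)\in n_j^\perp\times\R$ we set
\[
p:=p_j+\delta z'+\delta^2z_dn_j,\qquad\widetilde\Theta(z):=\Theta_j(Rp),\qquad Z:=\delta^{-2}\psi(p).
\]
Let $z$ lie in the support of $\widetilde\Theta$, and put $u:=p/|p|$. Then $1/4\leq|p|\leq3$, $|u-u_{k,j}|\leq2\delta$ and $p=r_\tau(u)u-\delta^2Zu$. By \eqref{Norms}, the point $r_\tau(u)u$ lies within $O(\delta)$ of $p_j$ and within $O(\delta^2)$ of the tangent plane at $p_j$. Hence
\[
|z|\ll1+|Z|\qquad\text{and}\qquad|p-p_j|\ll\delta(1+|Z|).
\]
The vector $\nabla\psi(p_j)$ is parallel to $n_j$, and $\nabla\psi(p)=\nabla\psi(p_j)+O(|p-p_j|)$. It follows that the first derivatives of $Z$ with respect to $z$ are $O(1+|Z|)$. By \eqref{Norms}, those of order $n\geq2$ are $O(\delta^{-2}\delta^n\delta^{2-n})=O(1)$. All $z$-derivatives of $\chi_1(|p|)\phi_{k,j}(p)$ are $O(1)$.

The argument of $\Phi'$ is $(\delta^2/v)Z$, and $1/2\leq\delta^2/v\ll k^3$. Every derivative of $\Phi'$ at a point $t$ is $O(e^{-t^2/4})$. For $|\alpha|\leq N$ we thus obtain
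\[
|\partial^\alpha\widetilde\Theta(z)|\ll k^{3N}(1+|Z|)^Ne^{-Z^2/16}\ll k^{3N}(1+|z|)^{-d-1}.
\]
We now integrate by parts and undo the change of variables, whose Jacobian is $\ell^{d-1}/H$. This gives the claim with $|\langle\xi,n_j\rangle|/H$ in place of $|\xi|/H$. The two versions are equivalent, since $1/H\leq\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{QV}]
Assume first that $\ell<1$. Then $Rv\ll1/R$, so that $\sum_j\Theta_j$ is $O(e^{-R})$ outside the shell $\{x:|R\psi(x/R)|\leq1\}$. It vanishes for $|x|>3R$. The shell is covered by $O(R^{d-1})$ unit balls, and it meets the support of each $\Theta_j$ in a set of bounded diameter. Since $\Theta_j\geq0$ and $\sum_j\Theta_j\ll1$, Proposition~\ref{Diffraction} gives
\[
\sum_j\mu(\Theta_j)^2\leq\max_j|\mu|(\Theta_j)\cdot|\mu|\Big(\sum_j\Theta_j\Big)\ll R^{d-1}.
\]

From now on let $\ell\geq1$, so that $H\leq R$. For dyadic $Y\geq1$ we define
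\[
T_j(Y):=\{\xi\in\Xi_A:\ell|\pi_j\xi|\leq Y,\ |\xi|\leq YH,\ |\xi^*|\leq Y\}.
\]
By \eqref{Poisson}, Lemma~\ref{Plate} and Minkowski's inequality we have, for every $N$,
\begin{equation}\label{Minkowski}
\Big(\sum_j\mu(\Theta_j)^2\Big)^{1/2}\ll k^{3N}\sum_YY^{-N}\Big(\frac{\ell^{2(d-1)}}{H^2}\sum_j\big(\#T_j(Y)\big)^2\Big)^{1/2}.
\end{equation}
In the rest of this proof, $\lesssim$ denotes an inequality up to a constant factor and a power of $Y\log R$ whose exponent depends only on $d$ and $m$.

By \eqref{Repulsion}, every $\xi\in T_j(Y)$ satisfies $Y^{-m}\ll|\xi|\leq YH$. In particular, all $T_j(Y)$ are empty unless $1/H\lesssim1$, which we may therefore assume. We split $T_j(Y)$ into the sets $T_j(Y,U)$ on which $U/2<|\xi|\leq U$. Here $U\leq2YH$ is dyadic, and only $O(\log(RY))$ values of $U$ occur.

If $\xi\in T_j(Y,U)$, then $n_j$ lies within $O(Y/(\ell U))$ of $\pm\xi/|\xi|$. As the normals are $\delta/2$-separated, a given $\xi$ belongs to $T_j(Y,U)$ for at most
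\[
O\Big(\Big(1+\frac Y{\ell\delta U}\Big)^{d-1}\Big)\lesssim\Big(\frac HU\Big)^{d-1}
\]
indices $j$. Any two elements $\xi,\xi'$ of $T_j(Y,U)$ satisfy $|\xi\wedge\xi'|\ll UY/\ell$. Proposition~\ref{Pairs} now yields
\[
\sum_j\big(\#T_j(Y,U)\big)^2\lesssim\Big(\frac HU\Big)^{d-1}\Big(U^d+\frac{U^{d+1}}{\ell^{d-1}}\Big)\lesssim H^d+\frac{H^{d+1}}{\ell^{d-1}}.
\]
We sum over $U$ by the Cauchy--Schwarz inequality. Using $\ell^2H=R$ we obtain
\[
\frac{\ell^{2(d-1)}}{H^2}\sum_j\big(\#T_j(Y)\big)^2\lesssim\frac{R^{d-1}}H+\Big(\frac R\ell\Big)^{d-1}\lesssim R^{d-1}.
\]
We can thus choose $N=N(d,m)$ such that the sum over $Y$ in \eqref{Minkowski} converges. Since $k\ll\log R$, this finishes the proof.
\end{proof}

\begin{corollary}[Large deviations in one position]\label{Deviation}
There is $c=c(d,m)$ such that for all sufficiently large $R$,
\[
\mathbb P\Big(\tau_*=\infty\ \text{ and }\ |\mu(f_{k_2})|>R^{\frac{d-1}2}(\log R)^c\Big)\leq e^{-(\log R)^2}.
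\]
\end{corollary}

\begin{proof}
A continuous martingale which starts at zero and has quadratic variation at most $S$ exceeds $\lambda$ in absolute value with probability at most $2e^{-\lambda^2/(2S)}$; see \cite[Ch.~IV, \S3]{RY}. We apply this to $\mu(f_{\min(\tau,\tau_*)})-\mu(f_{\min(k_1,\tau_*)})$ for $k_1\leq\tau\leq k_2$. By \eqref{Ito} and Proposition~\ref{QV} we can take $S\ll R^{d-1}(\log R)^{c_1+1}$. In view of Lemma~\ref{Initial}, the claim holds with $c:=c_1/2+2$.
\end{proof}

\subsection{From one position to all positions}

\begin{proof}[Proof of Theorem \ref{Model}]
Fix a compact set $\mathcal A$ and a bounded fundamental domain $\mathcal D$ for $\Gamma$. For every large dyadic $R_0$ we choose a subset of $[R_0/2,4R_0]\times\mathcal A\times\mathcal D$ which is a product of $R_0^{-3d}$-dense subsets of the three factors and has $R_0^{O(1)}$ elements. We apply Corollary~\ref{Deviation} and the Borel--Cantelli lemma. Almost surely on $\{\tau_*=\infty\}$, for all large $R_0$, every point $(R,A,y)$ of this net satisfies
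\begin{equation}\label{Net}
|\mu_{A,y}(f^R)|\leq R^{\frac{d-1}2}(\log R)^c.
\end{equation}
Here $f^R$ denotes the function $f_{k_2}$ associated with $R$.

Now let $(R,A,y)\in[R_0,2R_0]\times\mathcal A\times\mathcal D$ be arbitrary. Choose net points $(R^\pm,A',y')$ such that $A'$ and $y'$ are within $R_0^{-3d}$ of $A$ and $y$, and
\[
R_0^{-d}\leq\pm(R^\pm-R)\leq2R_0^{-d}.
\]
For $\gamma\in\cO^d$ put $x:=A(\gamma+y_1)$ and $x':=A'(\gamma+y_1')$. Only $O(R^d)$ elements $\gamma$ contribute to $\omega_{A,y}(RB)$ or to $\omega_{A',y'}(f^{R^\pm})$. For each of them $|x-x'|\ll R^{1-3d}$, and the two weights differ by $O(R^{-3d})$.

For the times $k_2$ associated with $R^\pm$, both $v_{k_2}$ and $\|r-r_{k_2}\|_\infty$ are $O(R^{-4d})$. For $|x|\asymp R$, replacing $x$ by $x'$ changes $r(x)-|x|/R$ by $O(R^{-3d})$. Replacing $R$ by $R^\pm$ changes it by an amount of sign $\pm$ and of order $R^{-d-1}$, which dominates all of these errors. For large $R_0$ it follows that
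\[
f^{R^-}(x')-R^{-d}\leq\one_{RB}(x)\leq f^{R^+}(x')+R^{-d}.
\]
Summing over $\gamma$ we get
\[
\omega_{A',y'}(f^{R^-})-O(1)\leq\omega_{A,y}(RB)\leq\omega_{A',y'}(f^{R^+})+O(1).
\]
Moreover, $|f^{R^\pm}-\one_{RB}|\leq R^{-d}$ outside an $O(R^{-d})$-neighbourhood of $\partial(RB)$, and hence
\[
\dens(A')\int f^{R^\pm}=\dens(A)\vol(RB)+O(1).
\]
Together with \eqref{Net} this gives the required estimate for large $R$. For bounded $R$ it follows from the first claim of Proposition~\ref{Diffraction}.

Finally, the body $B$ and the exponent $c$ do not depend on $\mathcal A$. We exhaust $\mathrm{GL}_d(\R)$ by countably many compact sets, and conclude that almost every outcome in the event $\{\tau_*=\infty\}$ provides a body as in the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Moser} and \ref{Body}]
Apply Theorem~\ref{Model} with $\F=\Q$. If $L=A\Z^d$ and $g\in G$, then the Dirac comb of $g^{-1}L$ has the form $\omega_{kA,y}$ with $k\in O(d)$. Choosing $\mathcal A:=O(d)A$ we obtain Theorem~\ref{Body}. The upper bound in Theorem~\ref{Moser} follows by taking $C=RB$ with $\vol(RB)=V$ and increasing $c$. The lower bound follows from Theorem~\ref{BraggLower} and Lemma~\ref{OneSided}.
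\end{proof}

\appendix

\section{Counting nearly parallel Bragg peaks}\label{AppPairs}

In this appendix we prove Proposition~\ref{Pairs}. We write $\lesssim$ for an inequality up to a constant factor and a power of $Y$ whose exponent depends only on $d$ and $m$. We denote the norm of a fractional ideal $\mathfrak a$ by $N\mathfrak a$, and we set
\[
\cO_Y:=\{a\in\cO:|\sigma_ia|\leq Y\text{ for }1\leq i\leq m\}.
\]
Two facts will be used.
\begin{enumerate}[(F1)]
\item Distinct elements $a,a'$ of a fractional ideal $\mathfrak a$ with $|\sigma_ia|,|\sigma_ia'|\leq Y_i$ for $1\leq i\leq m$ satisfy $|a-a'|\geq N\mathfrak a/\prod_i(2Y_i)$. Indeed, the norm of $a-a'$ is at least $N\mathfrak a$ in absolute value.
\item The height of a point $(a:b)\in\mathbb P^1(\F)$ is
\[
\hgt(a:b):=\frac{\max(|a|,|b|)\prod_i\max(|\sigma_ia|,|\sigma_ib|)}{N(a\cO+b\cO)}\geq1.
\]
By Schanuel's theorem \cite{Schanuel} there are $O(X^2)$ points of height at most $X$. For $\F=\Q$ this is obvious.
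\end{enumerate}

\begin{proof}[Proof of Proposition \ref{Pairs}]
Applying $qA^\top$ changes $U$, $W$ and $Y$ by bounded factors. It thus suffices to count pairs of non-zero vectors $\xi,\xi'\in\cO_Y^d$. By symmetry we may assume that $a:=\xi_1$ has the largest absolute value among all coordinates of $\xi$ and $\xi'$. We first count the pairs with $X/2<|a|\leq X$ for a dyadic $X\leq2U$. By (F1) we may assume $1\lesssim X$.

Fix $a$ and $b:=\xi'_1$, and put
\[
\mathfrak g:=a\cO+b\cO,\qquad Y_i:=\max(|\sigma_ia|,|\sigma_ib|),\qquad\lambda:=\frac{N\mathfrak g}{Y_1\cdots Y_m}\asymp\frac X{\hgt(a:b)}.
\]
Then $1\lesssim\lambda$, since $Y_i\leq Y$. If $\F=\Q$, then $\lambda$ is the greatest common divisor of $a$ and $b$.

Consider first the pairs $(s,s')\in\cO_{2Y}^2$ with $|s|,|s'|\leq2X$ and $as'=bs$. They have the form $z(a,b)$, where $z\in\mathfrak g^{-1}$, $|z|\leq4$ and $|\sigma_iz|\leq2Y/Y_i$. By (F1) their number is
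\begin{equation}\label{Homogeneous}
\lesssim1+\lambda\lesssim\lambda.
\end{equation}
Now let $2\leq l\leq d$. The number $a\xi'_l-b\xi_l$ lies in $\mathfrak g\cap[-W,W]$, and its $i$-th conjugate is bounded by $2YY_i$. By (F1) it can take $\lesssim1+W/\lambda$ values. Two choices of $(\xi_l,\xi_l')$ with the same value differ by a pair counted in \eqref{Homogeneous}. Hence there are $\lesssim\lambda+W$ choices for $(\xi_l,\xi'_l)$, and $\lesssim\lambda^{d-1}+W^{d-1}$ choices for $(\xi,\xi')$ with given $(a,b)$.

By (F1) there are $\lesssim X^2$ possible pairs $(a,b)$. The associated point $P=(a:b)$ satisfies $\hgt(P)\lesssim X$, and by \eqref{Homogeneous} each $P$ arises from $\lesssim X/\hgt(P)$ such pairs. Using (F2) and $d\geq2$, we see that the total number of pairs $(\xi,\xi')$ is
\[
\lesssim\sum_{\hgt(P)\lesssim X}\Big(\frac X{\hgt(P)}\Big)^d+X^2W^{d-1}\lesssim X^d\log(2+X)+X^2W^{d-1}.
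\]
Summing over dyadic $X\leq2U$ completes the proof.
\end{proof}

\end{document}
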